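\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[text={450pt,575pt},headheight=9pt,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}\newcommand{\V}{\mathcal V}\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}\newcommand{\mm}{\mathfrak m}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Art}{\operatorname{Art}}
\title[Miniversal toric deformations in all degrees]{Minkowski decompositions and miniversal deformations of toric singularities in all degrees}
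\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For an affine toric variety $X_\sigma$ and one primitive degree $m$,
Filip described the deformations in the degrees $-jm$, $j\ge1$, by
lattice-friendly Minkowski decompositions of the slice
$P_m=\sigma\cap[m=1]$. We study how different degrees fit together.
We construct the entire miniversal deformation of every isolated toric
threefold singularity, Gorenstein or not. Its base is the product of
the bases for the individual degrees, and its components correspond to
the choices of a maximal decomposition of each slice. For isolated
singularities of higher dimension, the product formula holds for all
negative degrees together. It holds for all degrees if the singularity
is smoothable, and it fails in general. We classify the smoothable
isolated toric singularities of dimension at least three, together with
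their smoothing components. For any $X_\sigma$ that is smooth in
codimension two, we also determine the universal family and its
components for any finite set of degrees with a common sign pattern.
\end{abstract}
\maketitle

\section{Introduction}

The deformation theory of a toric singularity is graded by the
character lattice. Much is known about each degree separately, but the
components of the miniversal base and the existence of smoothings
depend on all degrees at once.

Complete answers are known in two classical cases. For surfaces, the
components correspond to the $P$-resolutions of Koll\'ar and
Shepherd-Barron \cite{KSB}; see also \cite{Stevens}. For isolated
Gorenstein singularities of dimension at least three only one degree
occurs, and Altmann \cite{Alt97} constructed the miniversal family and
described its components by Minkowski decompositions. Among isolated
$\Q$-Gorenstein toric singularities of dimension at least three, only
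Gorenstein threefolds can be nonrigid \cite{Alt95}. Another result
concerning all degrees is the unobstructedness of Gorenstein terminal
toric fourfolds, proved by Filip and Zalar \cite{FZ}.

Without the Gorenstein condition, even an isolated threefold
singularity has deformations in many degrees, and these have been
treated one primitive degree at a time. Altmann \cite{Alt00} computed
the homogeneous tangent spaces. Altmann and Kastner \cite{AK}
constructed the versal family in one negative degree for varieties that
are smooth in codimension two, and compared it in dimension three with
that of an associated Gorenstein singularity \cite[Theorem~7.1]{AK}.
Their hypotheses were weakened in \cite{ACF}. Most recently, Filip
\cite{Filip} treated the multiples of an arbitrary primitive degree on
an arbitrary affine toric variety. In this paper we remove the
restriction to a single ray of degrees for varieties that are smooth
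in codimension two.

Let $\LL$ be a lattice of rank $d$ with dual $N$, and let
$\sigma\subset N_{\mathbb R}$ be a strongly convex rational polyhedral
cone of dimension $d$. Put
\[
 S=\sigma^\vee\cap\LL,\qquad X=\Spec\C[S],\qquad
 P_m=\sigma\cap[m=1]\quad(m\in\LL).
\]
Let $\Def^X$ be the deformation functor of $X$ on the category $\Art$
of local Artinian $\C$-algebras with residue field $\C$. For a
subsemigroup $\Gamma\subset\LL\setminus\{0\}$, let $\Art_\Gamma$ consist
of the $\LL$-graded such algebras whose maximal ideal has degrees in
$\Gamma$, and let $\Def^X_\Gamma$ classify graded deformations over
them. By \cite[Theorem~1.2]{Filip}, for primitive $m$ and
$\Gamma=\Z_{>0}m$ this functor is prorepresented by the completion
$\widehat B_m$ of a graded algebra $B_m$. The reduced components
correspond to the maximal lattice-friendly decompositions of $P_m$,
whose definition is recalled in Subsection~\ref{subsec:components}.
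If $P_m$ is empty, then $B_m=\C$.

If $X$ has an isolated singularity, then $\Def^X$ has a hull $H_X$.
We choose it torus-equivariantly, so that graded deformations have
graded classifying maps; see \cite{Rim} and \cite[Subsection~3.3]{Filip}.
Killing the parameters whose degree is not in $\Z_{>0}m$ gives
$\widehat B_m$ \cite[Theorem~1.3]{Filip}. We write $H_{X,S}$ for the
quotient by the parameters whose degree is not in $S$. It is the base
for all negative degrees together.

Let $\V$ be the set of primitive ray generators of $\sigma$. We call
the compact faces of
\[
 \Theta=\operatorname{conv}(\V)+\sigma
\]
\emph{cells}. The cones over the cells subdivide $\sigma$ without new
rays. They define the small projective modification $Z\to X$ on which
$K_Z$ is $\Q$-Cartier and ample. A maximal cell $F$ has \emph{height
one} if some $m_F\in\LL$ is identically $1$ on $F$.

Section~\ref{sec:gluing} describes deformations by gluing toric charts.
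This replaces the equations of $X$ by identities in a group of
automorphisms of the torus. In Section~\ref{sec:several} we show that
these identities split along the cells, and we obtain universal
families in several degrees. Section~\ref{sec:threefolds} applies the
same splitting to all degrees of a threefold.
Section~\ref{sec:higher} lifts deformations from $X$ to $Z$ in every
dimension, and Section~\ref{sec:smoothings} determines the smoothing
components.

Our results are the following.

\begin{theorem}\label{thm:main}
Let $X$ have an isolated singularity and dimension $d\ge3$.
\begin{enumerate}
\item If $d=3$, or if $X$ is smoothable, there is a graded isomorphism
\[
 H_X\simeq\widehat{\bigotimes}_m\widehat B_m,
\]
where $m$ runs through the finitely many primitive degrees with
$T^1_X(-m)\ne0$. The reduced components of the miniversal base
correspond bijectively to the families $(\mathcal D_m)_m$ of maximal
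lattice-friendly decompositions of these slices $P_m$. If
$\mathcal D_m$ has $k_m$ summands, the component is smooth of
dimension $\sum_m(k_m-1)$.
\item Without either hypothesis in \textup{(1)}, the same statements
hold for $H_{X,S}$, with $m$ restricted to $S$.
\item For every $d\ge4$ there is an $X$ for which both the product
formula and the component correspondence fail for $H_X$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:smoothing}
Let $X$ be singular, with an isolated singularity.
\begin{enumerate}
\item For $d=3$, $X$ is smoothable if and only if every maximal cell
has height one, has primitive sides, and is a Minkowski sum of lattice
segments and unimodular triangles. The smoothing components correspond
bijectively to the choices of such a decomposition of each maximal cell.
\item For $d\ge4$, $X$ is smoothable if and only if $Z$ is smooth, the
exceptional locus of $Z\to X$ is one-dimensional, and
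$K_Z\cdot C\ge d-2$ for every exceptional curve $C$. In that case the
miniversal base is smooth.
\end{enumerate}
\end{theorem}

The next two theorems allow non-isolated singularities.

\begin{theorem}\label{thm:several}
Let $X$ be smooth in codimension two. Let $m_1,\ldots,m_s$ be distinct
primitive degrees that are positive on the same subset of $\V$, and
suppose that their slices have a compact edge. Let $\Gamma$ be the
semigroup they generate. There is an explicit graded algebra $B_\Gamma$
carrying a free family of finite type whose completion is universal for
$\Def^X_\Gamma$. The reduced components of $\Spec\widehat B_\Gamma$
correspond bijectively to the maximal compatible tuples of
lattice-friendly decompositions of $P_{m_1},\ldots,P_{m_s}$
\textup{(}Definition~\ref{def:compatible}\textup{)}. A tuple with
$k_1,\ldots,k_s$ summands gives a smooth component of dimension
$\sum_i(k_i-1)$.
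\end{theorem}

\begin{theorem}\label{thm:modification}
Let $X$ be smooth in codimension two. Taking global sections is an
isomorphism onto $\Def^X$ from the functor of those deformations of $Z$
that are trivial on the chart of each two-dimensional cone. If $X$ has
an isolated singularity and $d\ge4$, all these deformations of $Z$ are
locally trivial.
\end{theorem}

A toric threefold has a hull only if its singularity is isolated, so
Theorem~\ref{thm:main} covers every affine toric threefold that has a
hull. We do not treat varieties that are singular in codimension two,
which \cite{Filip} allows for one ray of degrees. The product formula is
false for them, as the cone over the rational normal quartic shows
\cite{Pinkham}. For nonsmoothable isolated singularities with $d\ge4$,
Theorem~\ref{thm:modification} identifies the deformation functor, but
we do not classify all components. By Example~\ref{ex:failure}, such a
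classification would include one for all smooth projective toric
varieties of dimension $d-1$.

Deforming a singularity through its smooth locus goes back to
Schlessinger \cite{Sch71}. Our gluing data are close to the cochains
that Ilten and Robins \cite{IR} use for locally trivial deformations,
and regluing along a wall was used for smooth toric surfaces by Ilten
\cite{Ilten}. Theorem~\ref{thm:modification} is an analogue, over
Artinian bases, of the lifting to $P$-resolutions in \cite{KSB}. For
related results on one-parameter deformations without a
$\Q$-Gorenstein hypothesis, see \cite{dFH,ST}.

\section{The construction of deformations by gluing}\label{sec:gluing}

In this section we describe deformations by cosets of automorphism
groups and prove two identities in these groups.

We call the elements of $\V$ \emph{vertices}. A pair of vertices
spanning a face of $\sigma$ is an \emph{edge}, and $\mathcal G$ denotes
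the resulting graph. We identify a cell with its set of vertices.
Every edge is a one-dimensional cell, and the other one-dimensional
cells are called \emph{chords}. Write $m(v)$ for the pairing. The
vertices of $P_m$ are the points $v/m(v)$ with $m(v)>0$, and such a
point is integral exactly when $m(v)=1$. The compact edges of $P_m$
correspond to the edges on which $m$ is positive. We use two standard
facts. The compact faces of a nonempty $P_m$ form a contractible
complex, and the vertices of a polytope at which a linear function
exceeds a given value span a connected subgraph.

For $J\subset\V$, let $X_J=\Spec A_J$ be the toric variety of the cone
spanned by $J$, and put $\g_J=\operatorname{Der}A_J$. Thus
$\g=\g_\varnothing$ is spanned by the derivations $\chi^{-m}\partial_n$
of $\C[\LL]$, where $n\in N_\C$ and $\partial_n\chi^u=u(n)\chi^u$.
Such a derivation lies in $\g_v$ exactly when $n$ belongs to
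\begin{equation}\label{eq:Nv}
 N_v(m)=\begin{cases}
 N_\C,&m(v)\le0,\\ \C v,&m(v)=1,\\ 0,&m(v)\ge2.
 \end{cases}
\end{equation}
For $R\in\Art$, let $G_J=G_J(R)=\exp(\mm_R\otimes\g_J)$ be the group of
automorphisms of $R\otimes A_J$ reducing to the identity. It is a
subgroup of $G=G_\varnothing$, and $G_J=\bigcap_{v\in J}G_v$. For a
small extension $R'\to R$ with kernel $E$, the map $G_J(R')\to G_J(R)$
is surjective. Its kernel $1+E\otimes\g_J$ is central in $G(R')$.

\begin{definition}
A \emph{configuration} on $J$ over $R$ is a family of cosets
$(g_vG_v)_{v\in J}$ in $G$. A subset of $J$ is \emph{aligned} if its
cosets have a common representative. The configuration is
\emph{admissible} if every pair that spans a face of the cone over $J$
is aligned. When $J$ is not mentioned, we mean $J=\V$.
\end{definition}

\begin{lemma}\label{lem:gluing}
The rule $(g_vG_v)\mapsto\bigcap_{v\in J}g_v(R\otimes A_v)$ identifies
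$G$-orbits of admissible configurations on $J$ with isomorphism classes
of deformations of $X_J$ that are trivial on the charts of the
two-dimensional faces. It commutes with base change and with
restriction to faces, and the deformation is trivial exactly when $J$
is aligned.

If $X$ is smooth in codimension two, this describes all of $\Def^X$.
It also describes graded deformations, if only degree-preserving
automorphisms are used.
\end{lemma}
\begin{proof}
The charts of the faces of dimension at most two cover the complement
of a closed set of codimension at least three. Since $X_J$ is
Cohen--Macaulay, deformations of $X_J$ and of this open set correspond
under restriction and global sections; see \cite[Part~I, \S9]{Artin} or
\cite[Appendix~A]{IR}.

Trivialize a deformation over the torus. A trivialization over a chart
$X_e$ then restricts to an element $g_e\in G$. For $v\in e$, the ring
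of the deformed chart $X_v$ is $g_e(R\otimes A_v)\subset R[\LL]$, and
this subring determines the coset $g_eG_v$. We obtain an admissible
configuration. Conversely, common representatives $g_e$ glue the
trivial deformations of the $X_e$. Changing the trivialization over the
torus gives the action of $G$. A graded deformation of a smooth chart
is trivialized by homogeneous lifts of its coordinates, which proves
the last assertion.
\end{proof}

A configuration over the dual numbers splits into homogeneous parts.
Its part of degree $-m$ is a family of classes $n_v\in N_\C/N_v(m)$,
which we call a \emph{first-order configuration}. If $m$ is positive on
an aligned pair $e$, its common representative $n_e\in N_\C$ is unique.
For a polygon $\Pi$, write $\vec e$ for the vectors of its cyclically
oriented sides. Let $V_m$ be the space of complex functions $t$ on the
compact edges of $P_m$ such that $t_e=t_{e'}$ whenever $e,e'$ meet at a
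nonintegral vertex, and $\sum_{e\subset\Pi}t_e\vec e=0$ for every
compact two-dimensional face $\Pi$.

\begin{lemma}[{\cite[(2.7)]{Alt00}}]\label{lem:T1}
If $X$ is smooth in codimension two, then $t_e=m(n_e)$ identifies
$T^1_X(-m)$ with $V_m$ modulo the constant functions. In particular,
$T^1_X(-m)=0$ unless $m$ is primitive.
\end{lemma}
\begin{proof}
By \eqref{eq:Nv}, the condition $n_e-n_{e'}\in N_v(m)$ at a common
vertex says that $n_e-n_{e'}=(t_e-t_{e'})v/m(v)$, and that $t_e=t_{e'}$
if $m(v)\ge2$. Given $t$, these equations are solvable exactly when
they are consistent around each $\Pi$, which means $\sum t_e\vec e=0$.
The solution is unique up to a common translation.
\end{proof}

Let $f\in\mm_R\otimes\C[\LL]$ involve only monomials $\chi^{-m}$ with
$m(v)=1$. Put
\[
 \tau_v(f)=\exp(f\partial_v)\in G_v,\qquad
 \tau_v(f)(\chi^u)=\chi^u(1+f)^{u(v)}.
\]
This is a translation of the affine coordinate of $X_v$, so
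$\tau_v(f)\tau_v(f')=\tau_v(f+f')$.

\begin{lemma}\label{lem:loop}
Let $w_1,\ldots,w_k$ be vertices, and let $f_1,\ldots,f_k$ involve only
monomials $\chi^{-m}$ with $m(w_l)=1$ for all $l$. Put
$p_l=f_1+\cdots+f_l$ and $\vec e_l=w_{l+1}-w_l$, where $w_{k+1}=w_1$.
Then
\begin{equation}\label{eq:partial}
 \tau_{w_1}(f_1)\cdots\tau_{w_i}(f_i)(\chi^u)
 =\chi^u(1+p_i)^{u(w_i)}\prod_{l<i}(1+p_l)^{-u(\vec e_l)}.
\end{equation}
The product of all $k$ factors is the identity if and only if
\begin{equation}\label{eq:loop}
 p_k=0,\qquad \sum_lp_l^j\,\vec e_l=0\quad\text{for all }j\ge1.
\end{equation}
\end{lemma}
\begin{proof}
By induction, the first $i-1$ factors send $f_i$ to $f_i/(1+p_{i-1})$.
They therefore send $1+f_i$ to $(1+p_i)/(1+p_{i-1})$, which gives
\eqref{eq:partial}. Suppose that the full product is the identity.
Taking for $u$ one of the degrees $m$ gives $p_k=0$. Now take
logarithms in \eqref{eq:partial}. The terms with different exponents
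$j$ involve different monomials, so they vanish separately. The
converse follows from the same expansion.
\end{proof}

\begin{lemma}\label{lem:dissection}
Cut a disc with boundary points $v_1,\ldots,v_r$ into pieces along
noncrossing arcs that join these points. Two-sided pieces are allowed.
Attach an element of a group to each corner of each piece. Let $L_p$ be
the product around a piece $p$. Let $h_i$ be the product of the corners
at $v_i$, ordered from the side $v_{i-1}v_i$ to the side $v_iv_{i+1}$.
If every $L_p$ is central, then $h_1\cdots h_r=\prod_pL_p$.
\end{lemma}
\begin{proof}
If there are several pieces, some piece $p$ has only one arc in its
boundary. Its corners are consecutive in the cyclic word
$h_1\cdots h_r$. Removing their central product $L_p$ leaves the word
of the disc without $p$, and we conclude by induction. Cyclic rotation
conjugates a word, so it does not change a central value.
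\end{proof}

\section{Universality in several degrees}\label{sec:several}

In this section we prove Theorem~\ref{thm:several} and keep its
hypotheses. Let $\V_+$ be the set of vertices on which the $m_i$ are
positive. The edges in $\V_+$ index the compact edges of each $P_{m_i}$.

\subsection{The universal family}

Fix an edge $e_0$ in $\V_+$. For every edge $e$ in $\V_+$, introduce
parameters $t_{i,e}$ of degree $m_i$. For a compact two-dimensional
face $\Pi$ of one of the slices, let $I(\Pi)$ be the set of those $i$
for which $\Pi$ is a face of $P_{m_i}$. Define $B_\Gamma$ as the quotient of
$\C[t_{i,e}]$ by the following relations. We set $t_{i,e_0}=0$, and
$t_{i,e}=t_{i,e'}$ if $e,e'$ meet at a vertex with $m_i(v)\ge2$. We also
set to zero all coefficients of the vector-valued Laurent polynomials
\begin{equation}\label{eq:base}
 \sum_{e\subset\Pi}\Bigl(\sum_{i\in I(\Pi)}t_{i,e}\chi^{-m_i}\Bigr)^j\vec e,
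 \qquad j\ge1.
\end{equation}
For $s=1$ these are the equations of \cite{Alt97,AK}.

The main point is that degrees with different restrictions to a
three-dimensional face do not interact there.

\begin{lemma}\label{lem:separation}
Let $\phi$ be a three-dimensional face of $\sigma$ with cyclically
ordered vertices $v_1,\ldots,v_r\in\V_+$. Let $f_l$ be an
$\mm_R$-linear combination of the $\chi^{-m_i}$ with $m_i(v_l)=1$, and
write $f_l=\sum_\mu f_{l,\mu}$ according to the restriction
$\mu=m_i|_\phi$. Then $\prod_l\tau_{v_l}(f_l)=1$ if and only if
$L_\mu:=\prod_l\tau_{v_l}(f_{l,\mu})=1$ for every $\mu$.
\end{lemma}
\begin{proof}
Let $E$ be the last nonzero power of $\mm_R$. By induction on the
length of $R$, either condition implies that every $L_\mu$ is trivial
modulo $E$. Thus $L_\mu=1+\delta_\mu$ is central.

We need only consider those $\mu$ that take the value $1$ at some
$v_l$. Since $\mu\ge1$ at all vertices of $\phi$, the vertices with
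value $1$ form a cell $F_\mu$. If it has at most two vertices, then
\eqref{eq:loop} gives $f_{l,\mu}\equiv0$ modulo $E$, so each factor of
$L_\mu$ is central. The remaining $F_\mu$ are distinct polygons in the
dissection of $\phi$ by cells. Attach the factors of $L_\mu$ to the
corners of $F_\mu$, and the identity to all other corners. Translations
at the same vertex commute, so Lemma~\ref{lem:dissection} gives
\[
 \prod_l\tau_{v_l}(f_l)=\prod_\mu L_\mu=1+\sum_\mu\delta_\mu.
\]
The derivation $\delta_\mu$ involves only monomials $\chi^{-m}$ with
$m|_\phi\in\Z_{>0}\mu$. The forms $\mu$ are primitive and distinct, so
the sum vanishes only if each term does.
\end{proof}

\begin{proposition}\label{prop:universal}
The ring $\widehat B_\Gamma$ prorepresents $\Def^X_\Gamma$. The common
representatives $g_e$ for the universal family are determined by
$g_{e_0}=1$ and
\begin{equation}\label{eq:family}
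 g_e^{-1}g_{e'}=\tau_v\Bigl(\sum_i(t_{i,e'}-t_{i,e})\chi^{-m_i}\Bigr)
 \qquad(v\in e\cap e').
\end{equation}
This family is the completion of a finitely generated graded
$B_\Gamma$-algebra that is free as a module.
\end{proposition}
\begin{proof}
Let $R\in\Art_\Gamma$, and use degree-preserving automorphisms.
By \eqref{eq:Nv}, $G_v=G$ for $v\notin\V_+$. For $v\in\V_+$, an element
of $\Gamma$ with value $1$ at $v$ is one of the $m_i$. Hence $G_v$
consists of the translations $\tau_v(\sum_ia_i\chi^{-m_i})$, where
$a_i\in R_{m_i}$ and $a_i=0$ unless $m_i(v)=1$. Moreover, $G_e=1$ for
every edge $e$ in $\V_+$.

An orbit of admissible configurations therefore determines, and is
determined by, the coefficients $a_i(e,e')$ of the translations
$g_e^{-1}g_{e'}$. For three edges at one vertex they satisfy
$a_i(e,e')+a_i(e',e'')=a_i(e,e'')$. The complex of compact faces is
simply connected. Hence such coefficients come from a configuration
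exactly when the product of the translations around each
three-dimensional face with vertices in $\V_+$ is trivial. By
Lemma~\ref{lem:separation}, this is condition \eqref{eq:loop} for the
integral vertices of each polygon $\Pi$.

The equations $p_k=0$ say that each $a_i$ sums to zero around each
polygon. Equivalently, $a_i(e,e')=t_{i,e'}-t_{i,e}$ for unique
$t_{i,e}\in R_{m_i}$ with $t_{i,e_0}=0$. The remaining equations are
\eqref{eq:base}. Indeed, the sides of $\Pi$ between two consecutive
integral vertices carry the same parameters, and adding a common term
to all $p_l$ does not change the system $\sum_lp_l^j\vec e_l=0$,
$j\ge0$. This gives a natural bijection between $\Def^X_\Gamma(R)$ and
the graded maps $B_\Gamma\to R$.

For the last assertion, choose an integral
$\ell\in\operatorname{int}\sigma$ on which all $m_i$ are positive.
Choose compatible homogeneous lifts $x_u$ of the $\chi^u$, $u\in S$, to
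the Artinian truncations of the family. They form bases. The coefficient
of $x_{u''}$ in $x_ux_{u'}$ has degree $u+u'-u''$. It therefore
stabilizes to an element of $B_\Gamma$, and it vanishes unless
$u''(\ell)\le(u+u')(\ell)$. These coefficients define an algebra
structure on $\bigoplus_{u\in S}B_\Gamma x_u$. As in \cite{Filip},
induction on $u(\ell)$ shows that the lifts of the generators of $S$
generate this algebra.
\end{proof}

\subsection{Components and compatible decompositions}\label{subsec:components}

For primitive $m$, take a lattice point of $[m=1]$ as origin. Consider
a Minkowski decomposition $P_m=Q_1+\cdots+Q_k$ into rational polyhedra
with the tail cone of $P_m$. It splits each vertex $p$ of $P_m$ into
vertices $q_i(p)$ of the $Q_i$. The decomposition is
\emph{lattice-friendly} if, for each $p$, at most one $q_i(p)$ is
nonintegral. As in \cite[Definition~4.1]{Filip}, we disregard the order
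and integral translations of the summands, and we omit summands that
are integral translates of the tail cone. Decompositions are ordered by
refinement. The following dictionary is essentially contained in
\cite{Alt00,AK}.

\begin{lemma}\label{lem:dictionary}
Suppose that $X$ is smooth in codimension two and that $P_m$ has a
compact edge. Lattice-friendly decompositions of $P_m$ with $k$
summands correspond bijectively to partitions of its compact edges into
$k$ blocks whose indicator functions lie in $V_m$. The bijection
respects refinement.
\end{lemma}
\begin{proof}
Let $e=[v/a,w/b]$ be a compact edge, so that $v,w$ are part of a basis
of $N$. Write $q_i(w/b)-q_i(v/a)=\lambda_i(w/b-v/a)$, where
$\lambda_i\ge0$ and $\sum\lambda_i=1$. Modulo $N$ we have
$q_i(v/a)\equiv\epsilon v/a$ and $q_i(w/b)\equiv\epsilon'w/b$, with
$\epsilon,\epsilon'\in\{0,1\}$. The coefficients of $v$ give
$\lambda_i\in\epsilon+a\Z$. Thus $e$ belongs to exactly one summand. If
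$a\ge2$, this is the summand whose vertex $q_i(v/a)$ is nonintegral.
In particular, a summand without compact edges is one of the omitted
ones. We obtain a partition as stated, and the indicator function $t$ of
the block of $Q_i$ satisfies $q_i(p)\equiv t_ep$ whenever $p\in e$.

Conversely, an indicator function $t\in V_m$ defines a Minkowski summand
up to translation \cite[(2.6)]{Alt00}. The class of $q(p)-t_ep$ modulo
$N$ does not depend on the pair $p\in e$. Requiring it to vanish fixes
the summand up to integral translation and makes the decomposition
lattice-friendly. Adding summands corresponds to merging blocks.
\end{proof}

\begin{definition}\label{def:compatible}
Lattice-friendly decompositions $\mathcal D_i$ of the $P_{m_i}$ are
\emph{compatible} if the following holds for each polygon $\Pi$ as
above. Whenever one summand is chosen from each $\mathcal D_i$ with
$i\in I(\Pi)$, the sides of $\Pi$ that belong to all chosen summands
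have vector sum zero. Tuples are ordered by refinement of each entry.
\end{definition}

The condition is automatic if no two slices share a compact
two-dimensional face.

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Proposition~\ref{prop:universal} gives the family. Let $(t_i)$ be a
closed point of $\Spec B_\Gamma$, and partition the edges into the level
sets of each $t_i$. Apply the Vandermonde determinant over the fraction
field of $\C[\LL]$. It shows that \eqref{eq:base} vanishes for all $j$
exactly when every level set of $e\mapsto(t_{i,e})_{i\in I(\Pi)}$ on the
sides of $\Pi$ has vector sum zero. By Lemma~\ref{lem:dictionary}, this
means that the partitions form a compatible tuple.

Compatibility is preserved by merging summands. The reduced base is
therefore the union, over the finitely many compatible tuples, of the
linear spaces on which each $t_i$ is constant on the blocks of
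$\mathcal D_i$. Such a space has dimension $\sum_i(k_i-1)$, and
inclusion of these spaces is refinement of tuples. The maximal ones are
the components, both before and after completion.
\end{proof}

\begin{example}
Let $X_0$ be the anticanonical cone over the del Pezzo surface of
degree six, with Gorenstein degree $R^*$. Take
$X=X_0\times\mathbb A^1$, $m_1=(R^*,0)$ and $m_2=(R^*,-1)$. The two
slices share a hexagon, which is a sum of three segments and also a sum
of two triangles. One of these segments and one of these triangles
share exactly one side. Thus only two of the four pairs of maximal
decompositions are compatible, and the base has two components, of
dimensions $4$ and $2$.
\end{example}

\section{The miniversal deformation of a threefold}\label{sec:threefolds}

In this section $d=3$ and $X$ has an isolated singularity. Order the
vertices $v_1,\ldots,v_r$ cyclically. The chords cut a cross-section of
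$\sigma$ into polygons, one for each maximal cell. An admissible
configuration is given by common representatives $g_i$ for the edges
$\{v_i,v_{i+1}\}$. Up to the action of $G$, it is thus given by elements
\begin{equation}\label{eq:boundary}
 h_i=g_{i-1}^{-1}g_i\in G_{v_i},\qquad h_1\cdots h_r=1.
\end{equation}

\begin{definition}
A \emph{hinge} is a pair $(m,v)\in\LL\times\V$ such that $m(v)=1$, the
degree $m$ is positive at both neighbours of $v$, and $m$ is not
positive on all of $\V$.
\end{definition}

Proposition~\ref{prop:universal}, with $s=1$, computes every $B_m$. If
$m$ is not positive on all of $\V$, the compact edges of $P_m$ form a
path, possibly empty. Then $B_m$ is a polynomial ring with one variable
$a_{m,v}$ for each hinge $(m,v)$, namely the jump of $t$ at $v$. There
are finitely many hinges, since $\dim T^1_X<\infty$. If $m$ is positive
on $\V$, the integral vertices of $P_m$ form a cell, if there are any.
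Then $B_m=\C$, unless this is a maximal cell $F$ and $m=m_F$. If $F$ has
vertices $w_1,\ldots,w_k$ and sides $\vec e_l=w_{l+1}-w_l$, then
\begin{equation}\label{eq:BF}
 B_{m_F}=\C[t_1,\ldots,t_k]\Big/
 \Bigl(t_k,\ \sum_lt_l^j\,u(\vec e_l):u\in\LL,\ j\ge1\Bigr).
\end{equation}
Let $H$ be the completed tensor product of all the $B_m$. The next lemma
allows us to combine their families.

\begin{lemma}\label{lem:hinge}
For every hinge $(m,v)$ there is a chord $\{v,w\}$ with $m(w)\le0$.
\end{lemma}
\begin{proof}
The tangent cone of $\Theta$ at $v$ is spanned by $v$ and the vectors
$x-v$, $x\in\V$. The form $m$ is positive at $v$ and negative at one of
the other generators. It is therefore negative on an extremal ray
spanned by some $x-v$. Since $x-v\notin\sigma$, the corresponding edge
of $\Theta$ is compact. Its other endpoint $w$ has $m(w)<1$, so $w$ is
not a neighbour of $v$ in $\mathcal G$.
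\end{proof}

For each hinge, choose such a chord and insert a thin two-sided piece
along it. Attach group elements to the corners of the resulting
dissection as follows.
\begin{itemize}
\item The piece of a hinge $(m,v)$ carries $\tau_v(a_{m,v}\chi^{-m})$
at $v$ and the inverse of this element at $w$. The latter lies in $G_w$
because $m(w)\le0$.
\item A maximal cell $F$ of height one carries
$\tau_{w_l}\bigl((t_l-t_{l-1})\chi^{-m_F}\bigr)$ at $w_l$, where
$t_0=0$.
\item Every other maximal cell carries the identity at each corner.
\end{itemize}
By Lemma~\ref{lem:loop}, the product around each piece is trivial over
$H$. The elements $h_i$ of Lemma~\ref{lem:dissection} therefore satisfy
\eqref{eq:boundary}. They define the graded formal deformation
\begin{equation}\label{eq:miniversal}
 \widehat{\mathcal A}=\varprojlim_\nu\ \bigcap_{i=1}^r
 h_1\cdots h_i\bigl((H/\mm_H^\nu)\otimes A_{v_i}\bigr).
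\end{equation}

\begin{proposition}\label{prop:miniversal}
The family \eqref{eq:miniversal} is miniversal for $\Def^X$.
\end{proposition}
\begin{proof}
Under Lemma~\ref{lem:T1}, the parameter $a_{m,v}$ gives the function on
the path that jumps by one at $v$ and nowhere else. A tangent vector
$(t_l)$ of $B_{m_F}$ gives, up to a constant, the function with value
$t_l$ between $w_l$ and $w_{l+1}$. Hence the Kodaira--Spencer map is
bijective in every degree.

Let $R'\to R$ be a small extension with kernel $E$. Let $H\to R$ be a
map for which the induced deformation lifts to $R'$. It suffices to
lift the map, since surjectivity of the Kodaira--Spencer map then lets
us match any prescribed lifting of the deformation.

Lift the parameters to $R'$ so that the linear relations in
\eqref{eq:BF} hold, and form $h_i\in G_{v_i}(R')$ by the same rules.
The product around the piece of a hinge is still trivial. By
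\eqref{eq:partial}, the product around a cell $F$ of height one is
$1+\delta_F$, where
\[
 \delta_F=\sum_{j\ge2}\frac{(-1)^j}{j}\,\chi^{-jm_F}
 \sum_lt_l^j\,\partial_{\vec e_l}\in E\otimes\g.
\]
Lemma~\ref{lem:dissection} gives $h_1\cdots h_r=1+\sum_F\delta_F$.

On the other hand, the trivializations over the torus and over the
smooth charts $X_e$ extend to the given lifting of the deformation.
Hence \eqref{eq:boundary} has a solution $h_i(1+\epsilon_i)$ over $R'$,
with $\epsilon_i\in E\otimes\g_{v_i}$. It follows that
\[
 \sum_F\delta_F+\sum_i\epsilon_i=0.
\]
For $j\ge2$, the degree $jm_F$ is at least $2$ at every vertex. By
\eqref{eq:Nv}, no $\epsilon_i$ has a part of degree $-jm_F$. These
degrees are distinct for distinct pairs $(j,F)$. Thus every $\delta_F$
vanishes, and the lifted parameters satisfy all relations of $H$.
\end{proof}

\begin{example}\label{ex:hexagons}
Let $F$ be the hexagon with vertices
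\[
 v=(1,0,0),\quad w=(0,1,0),\quad(-1,1,1),\quad(-1,0,2),\quad
 (0,-1,2),\quad(1,-1,1),
\]
and let $F'$ be its image under $(x,y,z)\mapsto(x+3z,y+3z,-z)$. The
cone spanned by $F\cup F'$ defines an isolated singularity that is not
$\Q$-Gorenstein. Its maximal cells are $F$ and $F'$, with $m_F=(1,1,1)$
and $m_{F'}=(1,1,5)$, and its only chord is $\{v,w\}$.

The two neighbours of $w$ sum to $v+5w$. A hinge at $w$ is thus given by
an integer $m(v)\le0$ and two positive integers with sum $5+m(v)$. There
are ten such hinges, and ten more at $v$. Both hexagons give the cone
over the del Pezzo surface of degree six, so
\[
 H_X\simeq
 \frac{\C[[a_1,\ldots,a_{20},b_0,b_1,b_2,c_0,c_1,c_2]]}
 {(b_0b_1,\ b_0b_2,\ c_0c_1,\ c_0c_2)}.
\]
The four components have dimensions $22,23,23,24$. By
Theorem~\ref{thm:smoothing}, all of them are smoothing components.
\end{example}

\section{Arbitrary dimension}\label{sec:higher}

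In this section we prove Theorem~\ref{thm:modification}. We then treat
the negative degrees of isolated singularities with $d\ge4$ and show
that the product formula does not extend to all degrees.

\subsection{Lifting deformations to the small modification}

\begin{lemma}\label{lem:rigid}
Consider an admissible first-order configuration of degree $-m$ on a
cell $F$. If $\max_Fm\ge2$, then $F$ is aligned. Otherwise $F$ is
aligned if and only if its face $F\cap[m=1]$ is aligned. In particular,
a two-dimensional cell is aligned unless $m$ is identically $1$ on it.
\end{lemma}
\begin{proof}
Vertices with $m(v)\le0$ impose no condition, which gives the second
assertion. The vertices with $m(v)\ge2$ span a connected subgraph of the
polytope $F$. Since $N_v(m)=0$ for them, they carry the same vector $n$.
If there are such vertices, then each vertex with $m(v)=1$ is adjacent
in $F$ to one of them, so $n$ represents its class too.
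\end{proof}

\begin{lemma}\label{lem:normalform}
Consider an admissible configuration over $R$ on a two-dimensional cell
$F$ with vertices $w_1,\ldots,w_k$. The sides $\{w_l,w_{l+1}\}$ have
common representatives $g_l$, with $g_0=g_k$, such that
$g_{l-1}^{-1}g_l=\tau_{w_l}(f_l)$, where $f_l$ involves only monomials
$\chi^{-m}$ with $m|_F=1$.
\end{lemma}
\begin{proof}
We use induction over a small extension with kernel $E$. Lifting the
$g_l$ and the $f_l$ gives
$g_{l-1}^{-1}g_l=\tau_{w_l}(f_l)(1+\epsilon_l)$ with
$\epsilon_l\in E\otimes\g_{w_l}$. Hence
\[
 \prod_l\tau_{w_l}(f_l)=1-\sum_l\epsilon_l.
\]
Consider the parts of the $\epsilon_l$ of degree $-m$. If $m|_F=1$, we
absorb them into the $f_l$. If $m|_F$ is a larger constant, they vanish.
In every other degree their sum is zero, by the displayed identity.
There we can write $\epsilon_l=\nu_l-\nu_{l-1}$ with $\nu_0=\nu_k$, and
the $\nu_l$ define an admissible first-order configuration on $F$. By
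Lemma~\ref{lem:rigid} it has a common representative $\nu$. Then
$\nu-\nu_l\in E\otimes(\g_{w_l}\cap\g_{w_{l+1}})$, and replacing $g_l$
by $g_l(1+\nu-\nu_l)$ removes these parts.
\end{proof}

We also need an observation on cells. Suppose that a cell $F$ is not
maximal among the cells in the smallest face $\phi$ of $\sigma$
containing it. The cells of $\phi$ that contain $F$ define a complete fan
in the nonzero space $\operatorname{span}\phi/\operatorname{span}F$.
Any linear form is nonnegative on some ray of this fan. Consequently,
\begin{equation}\label{eq:ascent}
 \begin{gathered}
 \text{a linear form vanishing on $F$ is nonnegative}\\
 \text{on some cell $F'\supset F$ with $\dim F'=\dim F+1$.}
 \end{gathered}
\end{equation}
For every cell $F$, fix a real linear form $\ell_F$ that equals $1$ on
$F$ and exceeds $1$ at all other vertices.

\begin{proof}[Proof of Theorem~\ref{thm:modification}]
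Apply Lemma~\ref{lem:gluing} to each cell. The deformations of $Z$ in
question correspond to the orbits of configurations in which all edges
and all chords are aligned. We must therefore show that every chord is
aligned in an admissible configuration. Let such a configuration over
$R'$ be given. By induction, assume the claim over $R$ for a small
extension $R'\to R$ with kernel $E$.

For a one-dimensional cell $\{v,w\}$, lift a common representative over
$R$ to representatives $g_v,g_w$ of the two cosets over $R'$, and write
$g_v^{-1}g_w=1+o$. The class
\[
 o_{vw}\in E\otimes\g/(\g_v+\g_w)
\]
of $o$ is independent of the choices, because $G_{\{v,w\}}(R)$ lifts to
$R'$ and $1+o$ is central. It vanishes exactly when $\{v,w\}$ is aligned
over $R'$.

Let $F$ be a two-dimensional cell, and take $g_l,f_l$ over $R$ as in
Lemma~\ref{lem:normalform}. Lift the $f_l$ using the same monomials.
Lift $g_{l-1}$ to a representative $g_l^-$ of the coset at $w_l$, and put
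$g_l^+=g_l^-\tau_{w_l}(f_l)$. Then $(g_l^+)^{-1}g_{l+1}^-=1+o_l$, where
$o_l$ represents the class of the $l$th side. Going around $F$ gives
$\prod_l\tau_{w_l}(f_l)=1-\sum_lo_l$. Therefore
\begin{equation}\label{eq:defects}
 \sum_lo_l=0\quad\text{in every degree $-m$ with $m$ nonconstant on $F$.}
\end{equation}

Fix $m$, and call $\{v,w\}$ \emph{bad} if $o_{vw}$ has a nonzero part of
degree $-m$. A bad pair is a chord on which $m$ is positive. For each
vertex $v$, fix $u_v\in\sigma^\vee$ vanishing at $v$ and at no other
vertex. Suppose that bad pairs exist. Among all bad ordered pairs
$(v,w)$ with $m(v)\le m(w)$, choose $e=(v,w)$ so that
\[
 (j,c)=\Bigl(m(v),\ \frac{m(w)-m(v)}{u_v(w)}\Bigr)
\]
is lexicographically maximal. The form $m-j\ell_e-cu_v$ vanishes on $e$.
By \eqref{eq:ascent}, it is nonnegative on a two-dimensional cell
$F\supset e$. Each vertex $x\ne v,w$ of $F$ then satisfies
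\[
 m(x)>j+cu_v(x)\ge j\ge1.
\]
Every other side of $F$ thus has a larger invariant $(j,c)$. For the
side at $v$, the second entry increases. For the side at $w$, either
$m(w)>j$ and the first entry increases, or $c=0$ and the second entry
increases. For the remaining sides, the first entry increases. Hence
none of these sides is bad. Since $N_x(m)=0$ for $x\ne v,w$, the parts
of degree $-m$ of their representatives $o_l$ lie in
$E\otimes(\g_v+\g_w)$. By \eqref{eq:defects}, the same holds for $e$.
This contradiction proves the first assertion.

Now let $X$ have an isolated singularity and let $d\ge4$. We show by
the same induction that every cell is aligned. Translate the
configuration on a cell $F$ by the inverse of a lifted common
representative. The result is an admissible first-order configuration
on $F$ with coefficients in $E$. Up to a common translation, it is
independent of the choices and compatible with passing to faces.

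Fix a degree $-m$. By Lemma~\ref{lem:rigid}, it suffices to treat cells
with $m|_F=1$. If $F$ lies in a proper face of $\sigma$, then $X_F$ is
smooth, so $F$ is aligned. If $F$ is any other nonmaximal cell, apply
\eqref{eq:ascent} to $m-\ell_F$. It gives a cell $F'\supset F$ with
$\max_{F'}m\ge2$, and $F'$ is aligned by Lemma~\ref{lem:rigid}. Finally,
let $F$ be maximal. Its dimension is at least three, so its
two-dimensional faces are aligned by the previous cases. The unique
representatives $n_e$ therefore agree on the sides of each such face.
Any two edges of a polytope are joined by a chain of two-dimensional
faces, so all $n_e$ agree and $F$ is aligned.
\end{proof}

\subsection{All negative degrees}

Let $X$ have an isolated singularity and let $d\ge4$. All proper faces
of $\sigma$ are simplicial, so all compact two-dimensional faces of the
slices are triangles. The linear equation in \eqref{eq:base} makes $t$
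constant on each triangle, and the higher equations follow. Thus
\begin{equation}\label{eq:polynomial}
 B_m=\operatorname{Sym}T^1_X(-m)^*\qquad\text{for every primitive }m.
\end{equation}
By a \emph{clique} we mean a set of pairwise adjacent vertices of
$\mathcal G$.

\begin{lemma}\label{lem:cliques}
For $m\in S$, the space $T^1_X(-m)$ is spanned by first-order
configurations of the following form. There are a clique $J$, a vertex
$v\in J$ and a connected component $W$ of $\mathcal G\setminus J$ such
that $m(v)=1$ and $m=0$ on $J\setminus\{v\}$, and we have $n_x=v$ for
$x\in W$ and $n_x=0$ otherwise.
\end{lemma}
\begin{proof}
Let $J_0$ be the set of vertices at which $m$ vanishes. Let $t\in V_m$,
and let $m(v)=1$. The complex of compact faces of $P_m$ is contractible.
By the Mayer--Vietoris sequence, the components of the link of $v$ in it
correspond to the components $W$ of
$\mathcal G\setminus(J_0\cup\{v\})$. Since $t$ is constant on triangles,
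it is constant on the edges from $v$ to each $W$. Setting $n_x=v$ on $W$
and $n_x=0$ elsewhere gives the indicator function of the compact edges
that meet $W$. This function is constant on the edges at each vertex
other than $v$. Subtracting multiples of these functions for each $v$ in
turn therefore makes $t$ constant.

It remains to replace $J_0\cup\{v\}$ by a clique. The set $J_0$ spans a
simplicial face. Suppose that $w\in J_0$ is not adjacent to $v$. The
neighbours of $w$ outside $J_0$ are the vertices outside a face of the
vertex figure at $w$, so they span a connected subgraph of that figure.
This is a subgraph of $\mathcal G$, since three-dimensional faces are
simplicial, and it avoids $v$. Removing $w$ from $J_0$ therefore adds $w$
to one component and merges no components. The first-order configurations
are unchanged, since $N_w(m)=N_\C$. The smaller set still spans a face,
so we can repeat the argument until $J_0\cup\{v\}$ is a clique.
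\end{proof}

\begin{proposition}\label{prop:negative}
The ring $H_{X,S}$ is a power series ring.
\end{proposition}
\begin{proof}
Choose a basis of $\bigoplus_{m\in S}T^1_X(-m)$ as in
Lemma~\ref{lem:cliques}. Let $\Lambda$ be the power series ring with one
variable $a$ of degree $m$ for each basis element. Start with the trivial
configuration over $\Lambda$, in which all cliques are aligned. For each
basis element in turn, choose a degree-preserving common representative
$g$ for its clique $J$, and multiply the cosets at the vertices of $W$ on
the left by
\[
 g\,\tau_v(a\chi^{-m})\,g^{-1}.
\]
This element fixes the cosets at $J$, because $\tau_v(a\chi^{-m})\in G_J$.
Every clique is contained in $W\cup J$ or is disjoint from $W$, so all
cliques remain aligned.

We obtain a graded formal deformation whose Kodaira--Spencer map realizes
the chosen basis. A graded classifying map for it factors through
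$H_{X,S}\to\Lambda$. This map is bijective on cotangent spaces and
$\Lambda$ is a power series ring, so it is an isomorphism.
\end{proof}

\begin{example}\label{ex:failure}
Let $Y$ be a smooth projective toric variety of dimension at least three,
and let $X$ be the cone over $Y$ for a sufficiently high power
$\mathcal L$ of an ample line bundle. Then $X$ and $Y$ have the same
hull, by an argument of Schlessinger \cite{Sch73}. Indeed, let
$\mathcal E$ be the Atiyah extension of $T_Y$ by $\OO_Y$. For $i=1,2$,
Serre vanishing and duality give
\[
 H^i(X\setminus\{0\},T)=\bigoplus_{k\in\Z}H^i(Y,\mathcal E\otimes\mathcal L^k)
 =H^i(Y,\mathcal E)=H^i(Y,T_Y).
\]
The maps from the deformation functor of $(Y,\mathcal L)$ to those of $Y$
and of $X\setminus\{0\}$ are thus bijective on tangent and obstruction
spaces.

Ilten and Robins \cite[Subsection~1.2]{IR} found $\mathbb P^1$-bundles
$Y_0$ over Hirzebruch surfaces that are toric and have a reducible hull.
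By the K\"unneth formula, $Y=Y_0\times\mathbb P^{d-4}$ has the same hull
as $Y_0$. Its cone $X$ has dimension $d$ and a reducible miniversal base.
By \eqref{eq:polynomial}, however, each $B_m$ is a polynomial ring, so
each slice has only one maximal decomposition.
\end{example}

\section{Smoothing components}\label{sec:smoothings}

In this section $X$ has an isolated singularity and $d\ge3$. We prove
Theorem~\ref{thm:smoothing} and complete the proof of
Theorem~\ref{thm:main}.

Let $\widehat{\mathcal A}$ be a formal deformation of $X$ over a complete
local Noetherian domain $\Lambda$, and put
$\mathcal X=\Spec\widehat{\mathcal A}$. By
Theorem~\ref{thm:modification}, it comes from a formal deformation of $Z$.
Since $H^i(Z,\OO_Z)=0$ for $i>0$, an ample line bundle lifts.
Grothendieck's existence theorem then gives a projective morphism
$\pi:\mathcal Z\to\mathcal X$ with $\pi_*\OO_{\mathcal Z}=\OO_{\mathcal X}$.
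Differentials and vector fields below are the coherent sheaves obtained
from those of the formal families. Singular loci over $\Lambda$ are
defined by the $d$th Fitting ideal of the differentials.

The singular locus of $\mathcal X$, and the locus over which $\pi$ is not
an isomorphism, meet $X$ at most in the origin. They are therefore finite
over $\Lambda$. The deformation is a \emph{smoothing} if the singular
locus of $\mathcal X$ does not dominate $\Spec\Lambda$. By algebraization
\cite{Elkik}, this gives the usual notion of a smoothing component. From
now on $\Lambda$ is a power series ring.

\begin{lemma}\label{lem:criterion}
The deformation is a smoothing if and only if the generic fibre of
$\mathcal Z$ is nonsingular and $\pi$ contracts no curve in it.
\end{lemma}
\begin{proof}
If no curve is contracted, then $\pi$ is an isomorphism on generic
fibres. Conversely, the fibres of $\pi$ have dimension at most $d-2$, by
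semicontinuity. On the generic fibre, $\pi$ is an isomorphism outside
finitely many points, so it is small. A small projective birational
morphism onto a regular scheme is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:curves}
Suppose that $Z$ is Gorenstein and smooth outside its torus-fixed points,
that the exceptional locus has dimension at most one, and that
$K_Z\cdot C\ge d-2$ for every exceptional curve. Let $\Spec\Lambda_0$ be
a smooth component of the reduced miniversal base over which the generic
fibre of $\mathcal Z$ is nonsingular. Then it is a smoothing component.
\end{lemma}
\begin{proof}
Every wall $e$ between two maximal cells has its boundary in the boundary
of $\sigma$. It therefore separates $\sigma$, and the maximal cells form
a tree. The two sides of $e$ give open subsets of $Z$ that intersect in
the smooth chart $X_e$.

Let $\mathcal F$ be the restriction to $Z$ of the relative tangent sheaf
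of $\mathcal Z$. A vector field $\xi$ on $X_e$ defines a \v Cech cocycle
of $\mathcal F$ for the cover by maximal charts. Its value is $\pm\xi$ on
the pairs separated by $e$, and zero on the other pairs. These cocycles
span the finite-dimensional space $H^1(Z,\mathcal F)$. Indeed, after
subtracting them, a given cocycle vanishes on adjacent pairs. It then
vanishes on all pairs, by the cocycle identity over the torus.

Choose finitely many pairs $(e_i,\xi_i)$, $1\le i\le q$, whose classes
span. Lift the $\xi_i$ to the formal family, and reglue it along each
wall $e$ by $\exp(\sum_{e_i=e}s_i\xi_i)$. We obtain a family over
$\Lambda=\Lambda_0[[s_1,\ldots,s_q]]$ that is locally independent of the
$s_i$, so its generic fibre is still nonsingular. By versality, a
classifying map $H_X\to\Lambda$ for its blow-down can be chosen to lift
$H_X\to\Lambda_0$. Its kernel is a prime contained in the minimal prime
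of the component, so the two are equal. It therefore suffices to show
that the enlarged family, again denoted by $\mathcal Z$, has no contracted
curve in its generic fibre.

Let $\mathcal T$ and $\mathcal T'$ be its sheaves of vector fields relative
to $\Lambda$ and to $\Lambda_0$. There is a locally split exact sequence
\[
 0\longrightarrow\mathcal T\longrightarrow\mathcal T'
 \longrightarrow\OO_{\mathcal Z}^{\,q}\longrightarrow0.
\]
After restriction to $Z$, its connecting map is onto $H^1(Z,\mathcal F)$
by construction. Hence $H^1(Z,\mathcal T'|_Z)=0$. The fibres of $\pi$
have dimension at most one, so $R^1\pi_*$ is right exact. Nakayama's lemma
gives $R^1\pi_*\mathcal T'=0$, and likewise $R^1\pi_*\OO_{\mathcal Z}=0$.

Suppose that $C$ is a geometrically integral contracted curve, defined
over a finite extension of the fraction field of $\Lambda$. Then
$H^1(C,\OO_C)=0$, so $C$ is smooth of genus zero. Derivations extend
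uniquely across the field extension. Applying them to the ideal of $C$
exhibits the normal bundle $\mathcal N_C$ in the generic fibre as a
quotient of $\mathcal T'$. Therefore $H^1(C,\mathcal N_C)=0$, and
\[
 0\le\chi(\mathcal N_C)=d-3-K_{\mathcal Z/\Lambda}\cdot C.
\]
But $K_{\mathcal Z/\Lambda}$ is Cartier, and $C$ specializes to a nonzero
effective combination of exceptional curves of $Z$. Hence
$K_{\mathcal Z/\Lambda}\cdot C\ge d-2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}\textup{(1)}]
By Proposition~\ref{prop:miniversal} and \eqref{eq:BF}, a component is a
choice, for each maximal cell $F$ of height one, of a partition of its
sides into minimal blocks with vector sum zero. These blocks give a
decomposition $F=\sum_jQ_j$ into lattice polytopes. On the component, the
parameters $t_l$ take a common value $\lambda_j$ on the $j$th block, and
the $\lambda_j$ are generically distinct.

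Apply Lemma~\ref{lem:dissection} to the part of the disc behind each side
of a maximal cell. It shows that the configuration on that cell is, up to
the action of $G$, the one defined by its own corners. If a chord spans a
singular cone, or a maximal cell does not have height one, then $Z$ has a
singular chart that deforms trivially. By Lemma~\ref{lem:criterion}, there
is then no smoothing. We may thus assume that all maximal cells have
height one and primitive sides. In that case every lattice Minkowski
decomposition of a cell comes from a partition of its sides.

Put $U=\chi^{m_F}$, take $w_1$ as origin, and translate the $Q_j$ so that
$q_j(w_1)=0$. By \eqref{eq:partial}, the ring at the vertex $w_i$ is
generated by $U$ and the elements
$\chi^c\prod_j(U+\lambda_j)^{-c(q_j(w_i))}$, where
$c\in\LL\cap w_1^\perp$. The algebra
\[
 \bigoplus_c\C[\lambda,U]\,\chi^c\prod_j(U+\lambda_j)^{-\min c(Q_j)}
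\]
maps into all these rings and reduces onto $A_F$. It therefore induces
the deformation of $X_F$; this is Altmann's family \cite{Alt97}. For
distinct $\lambda_j$, its fibre is smooth where $U\ne-\lambda_j$ for all
$j$. Near $U=-\lambda_j$, it is isomorphic to a neighbourhood of the
boundary in the toric variety of the cone over $Q_j\times\{1\}$. The
family is positively graded, so every component of its singular locus
passes through the origin. Thus the generic fibre of $\mathcal Z$ is
nonsingular exactly when every $Q_j$ is a segment, necessarily primitive,
or a unimodular triangle.

This condition is necessary by Lemma~\ref{lem:criterion}. It is
sufficient by Lemma~\ref{lem:curves}, because $K_Z$ is Cartier and ample.
Decompositions into such summands are automatically maximal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}\textup{(2)}]
Suppose that the stated conditions hold. Then $H^2(Z,T_Z)=0$, so the
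miniversal base is smooth by Theorem~\ref{thm:modification}. It is a
smoothing component by Lemma~\ref{lem:curves}.

Conversely, take a smoothing over $\Lambda=\C[[t]]$. The formal
deformation of $Z$ is locally trivial by Theorem~\ref{thm:modification}.
The singular locus of $\mathcal Z$ is therefore flat over $\Lambda$, and
Lemma~\ref{lem:criterion} shows that $Z$ is smooth. It also shows that
$\pi$ is an isomorphism outside the origin of $X$.

We claim that $H^1(Z,\Omega^2_Z)=0$. This space is finite-dimensional.
Use the cover by the charts of the maximal cells. The part of degree $u$
of the \v Cech complex of $\Omega^2_Z$ depends only on the signs of the
numbers $u(v)$. It is thus the same for all positive multiples of $u$, and
only $u=0$ can contribute. A cocycle of degree zero has values
\[
 c_{FF'}\in\textstyle\bigwedge^2(F\cap F')^\perp\subset\bigwedge^2\LL_\C.
\]
If $F$ and $F'$ share a wall, then $(F\cap F')^\perp$ is a line and
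$c_{FF'}=0$. The cocycle identity now gives $c=0$, which proves the claim.

Consequently $t$ acts injectively on
$H^2(\mathcal Z,\Omega^2_{\mathcal Z/\Lambda})$. This module is supported
at the origin, so it vanishes. In particular, the class in
$H^1(\mathcal Z,\Omega^1_{\mathcal Z/\Lambda})$ of an ample line bundle
has square zero. Its square would restrict nontrivially to any complete
torus-invariant surface in $Z$. Hence there is no such surface, and the
exceptional locus is one-dimensional.

An exceptional curve $C$ lies on $d-1$ invariant surfaces, each of which
maps birationally onto its image in $X$. Its normal bundle is therefore
$\bigoplus_{i=1}^{d-1}\OO(-a_i)$ with all $a_i\ge1$, and
$K_Z\cdot C=\sum_ia_i-2$. If $K_Z\cdot C<d-2$, then all $a_i=1$ and
$H^1(C,\mathcal N_C)=0$. The curve then lifts over $\Lambda$ and gives a
contracted curve in the generic fibre, contrary to
Lemma~\ref{lem:criterion}.
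\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d=3$, Proposition~\ref{prop:miniversal} gives the product formula
for $H_X$, and killing the parameters of degree outside $S$ gives it for
$H_{X,S}$. Let $d\ge4$. Then $H_{X,S}$ is a power series ring by
Proposition~\ref{prop:negative}. If $X$ is smoothable, so is $H_X$, by
Theorem~\ref{thm:smoothing}. In both cases the product formula follows
from Lemma~\ref{lem:T1} and \eqref{eq:polynomial}.

By the case $s=1$ of Theorem~\ref{thm:several} and its proof, the reduced
components of $\Spec B_m$ are linear spaces of dimension $k_m-1$, indexed
by the maximal decompositions of $P_m$. Their products are the reduced
components of the product of these bases. This proves (1) and (2), and
Example~\ref{ex:failure} proves (3).
\end{proof}

\end{document}
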